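# Tracy–Widom limit for kernel matrices and rank U-statistics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the matrix obtained by evaluating a symmetric kernel at pairs of independent points of an arbitrary probability space. When the resolvent kernel of the associated integral operator is flat and its square is mixing, the eigenvalues at every regular spectral edge have Tracy–Widom fluctuations. The centering and scaling depend only on the spectrum of the operator and the mean diagonal entry. The kernel may be indefinite, and no concentration of quadratic forms is assumed. The flatness and mixing conditions hold for every symmetric rank U-statistic of fixed order. We deduce the Tracy–Widom law for the largest eigenvalue of the Hoeffding, Blum–Kiefer–Rosenblatt and Bergsma–Dassios matrices, and for the smallest eigenvalue of the Kendall matrix, in dimensions up to the order of the squared sample size.

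## 1. Introduction

Let $(\Omega,\mu)$ be a probability space, let $a$ be a real symmetric function on $\Omega^2$, and let $b$ be a real function on $\Omega$. All of these may depend on $p$. Given i.i.d. points $X_1,\dots,X_p$ with law $\mu$, the *kernel matrix* $H$ is defined by
$$H_{ij}=a(X_i,X_j)\quad(i\ne j),\qquad H_{ii}=b(X_i).$$
We denote its eigenvalues by $\lambda_1\ge\dots\ge\lambda_p$ and let $p\to\infty$.

### 1.1. Rank correlation matrices

Suppose that $p$ independent continuous variables are each observed $n$ times, and let $X_i\in\mathbb R^n$ be the sample of the $i$-th variable. A *rank U-statistic* $U(x,y)$ of order $d$ is the average of
$$h(x_{i_1},\dots,x_{i_d};y_{i_1},\dots,y_{i_d})$$
over distinct indices. Here $h$ is a fixed function of the relative order of the $x$'s and the relative order of the $y$'s. We assume $U(x,y)=U(y,x)$. The matrix of pairwise values of $U$, with a constant diagonal, is a kernel matrix on the set of $n!$ rankings.

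Kendall's tau has $h=\operatorname{sign}(x_1-x_2)\operatorname{sign}(y_1-y_2)$. To describe three degenerate examples, put
$$\psi(x)=(1_{x_1\le x_5}-1_{x_2\le x_5})(1_{x_3\le x_5}-1_{x_4\le x_5}),$$
$$\varsigma(x)=\operatorname{sign}\big(|x_1-x_2|+|x_3-x_4|-|x_1-x_3|-|x_2-x_4|\big).$$
Up to positive factors, Hoeffding's $D$, the Blum–Kiefer–Rosenblatt $R$ and the Bergsma–Dassios $\tau^*$ correspond to $h=\psi(x)\psi(y)$, $h=\psi(x)\psi(y_1,\dots,y_4,y_6)$ and $h=\varsigma(x)\varsigma(y)$, respectively.

### 1.2. Motivation

Building on the global law in [2], Bao [3] proved the Tracy–Widom law for the largest eigenvalue of the Kendall matrix when $p\asymp n$. He also pointed to the lack of a spectral theory for general high-dimensional U-statistics. His proof reduces the matrix to the linear part of its Hoeffding decomposition, which is a sample covariance matrix. This reduction is unavailable when the linear part vanishes or does not create the edge under study. Global laws have since been found for further nondegenerate U-statistics [4], for Kendall's tau with $p\asymp n^2$ [8], and for $D$, $R$ and $\tau^*$ with $p\asymp n$ [12].

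For general kernels, Koltchinskii and Giné [19] treated a fixed $a$. For inner-product kernels in high dimension, see [10, 21, 13] for the global law and [16, 18] for the limit of the norm. The most general edge universality results that we know of concern sample covariance matrices [9, 22, 24]. They require a feature dimension comparable to $p$ and concentration of all quadratic forms at the Frobenius scale, possibly after accounting for the norm [24].

Our aim is a theorem whose hypotheses involve only the kernel and its integral operator.

### 1.3. Global behavior of the spectrum

Put $\pi=p\mu$ and $(f,g)=\int fg\,d\pi$. Let $A$ be the operator on $L^2(\pi)$ with kernel $a$, and let $\theta$ run over its eigenvalues. Write $\langle B\rangle=p^{-1}\operatorname{Tr}B$ and $a_x=a(x,\cdot)$. We set $M_w=A(1+wA)^{-1}$ and
$$M_w(x,y)=a(x,y)-w\big(a_x,(1+wA)^{-1}a_y\big),\qquad \rho_w(x)=b(x)-w\big(a_x,(1+wA)^{-1}a_x\big).$$
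Let $X,Y$ be independent with law $\mu$. The spectrum of $H$ is governed by
$$z(w)=-\frac1w+\mathbb E\rho_w(X)=-\frac1w+\mathbb Eb(X)-\frac wp\sum_\theta\frac{\theta^2}{1+w\theta}.$$
This is the inverse Stieltjes transform of a freely infinitely divisible law with free cumulants $\langle A^j\rangle$, $j\ge2$. We use only its critical points, with a notion of regularity modeled on [17].

**Definition 1.1.** Let $w_*\neq0$ be real and put $N=w_*M_{w_*}$. We call $E_*=z(w_*)$ a *regular edge* if, for constants $c,C>0$,
$$\langle N^2\rangle=1,\qquad \|N\|\le C,\qquad |\langle N^3\rangle-1|\ge c.$$
The first condition says that $z'(w_*)=0$, and we have $z''(w_*)=2w_*^{-3}(\langle N^3\rangle-1)$. The edge is a *right* edge if $z''(w_*)>0$, and a *left* edge otherwise. We put
$$\gamma=\Big(\frac{2}{z''(w_*)}\Big)^{1/3},\qquad J=\#\{\theta:1+w_*\theta<0\},\qquad k_*=\begin{cases}J,&w_*<0,\\ p-J,&w_*>0,\end{cases}$$
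where the cube root is real.

### 1.4. Main results

**Assumption 1.2.** There are $c,C>0$ such that the following hold for every $q\ge1$, every $\varepsilon>0$ and all large $p$.

- **(A1)** $\|w_*a(X,Y)\|_{L^q}\le p^C$.
- **(A2)** Uniformly over complex $w$ with $|w/w_*-1|\le c$,
$$\|w_*M_w(X,Y)\|_{L^q}+\|w_*(\rho_w(X)-\mathbb E\rho_w(X))\|_{L^q}\le p^{-1/2+\varepsilon}.$$
- **(A3)** The operator on $L^2(\pi)$ with kernel $N(x,y)^2$, compressed to functions of mean zero, has norm at most $1-c$.

The $L^2$ norm of $w_*M_w(X,Y)$ is automatically $O(p^{-1/2})$. So (A2) asks that higher moments be comparable and that the diagonal be nearly constant. Condition (A3) excludes kernels that split the sample into non-interacting groups.

Let $\chi_1>\chi_2>\cdots$ be the $\mathrm{Airy}_1$ point process, the edge limit of the GOE. Thus $\chi_1$ has law $\mathrm{TW}_1$.

**Theorem 1.3 (Edge universality for kernel matrices).** *Let $E_*$ be a regular edge and suppose that Assumption 1.2 holds. At a right edge, for every fixed $l$,*
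$$\big(\gamma p^{2/3}(\lambda_{k_*+j}-E_*)\big)_{j=1}^l\Longrightarrow(\chi_j)_{j=1}^l.$$
*At a left edge, the same holds with $\lambda_{k_*+1-j}$ in place of $\lambda_{k_*+j}$.*

**Remark 1.4.** The operator $w_*A$ may have infinite rank and a growing number of diverging eigenvalues. Quadratic forms need not concentrate in any sense. For instance, take
$$a(x,y)=\cos(x_1-y_1)\,x_2\cdot y_2,\qquad b=1,$$
with $x_1$ a uniform angle and $x_2$ uniform on the unit sphere of $\mathbb R^p$. Then $M_w$ is a multiple of $A$, and the norm in (A3) tends to $1/2$, so the theorem applies. Yet $\cos 2x_1$ is a quadratic form of norm one in the feature vector. The theorem does not cover kernels for which $\rho_w$ varies at order one, nor edges that are not regular.

**Theorem 1.5 (Rank U-statistics).** *Let $H$ be the matrix of a rank U-statistic, and let $p,n\to\infty$. Then Assumption 1.2, and hence the conclusion of Theorem 1.3, holds at every regular edge for which $\operatorname{Tr}(w_*A)^2\le p^C$.*

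**Corollary 1.6.** *Let $H$ be the matrix of $D$, $R$ or $\tau^*$, and suppose $p\le Cn^2$. Let $w_*$ be the critical point of $z$ in $(-1/\max\theta,0)$. Then $\gamma p^{2/3}(\lambda_1-E_*)\Rightarrow\mathrm{TW}_1$.*

For the Kendall matrix, put
$$d_1=n-1,\qquad d_2=\binom{n-1}2,\qquad \theta_2=\frac{2p}{3n(n-1)},\qquad \theta_1=(n+1)\theta_2.$$
We will see that
$$z(w)=-\frac1w+\frac1p\sum_{i=1,2}\frac{d_i\theta_i}{1+w\theta_i}.\tag{1.1}$$

**Corollary 1.7.** *Let $H$ be the Kendall matrix and fix $c,C>0$.*

*(i) Suppose $|p/n-1|\ge c$ and $p\le(1-c)n^2/2$. If $w_*$ is the positive critical point of (1.1), then $\gamma p^{2/3}(\lambda_p-E_*)\Rightarrow\mathrm{TW}_1$.*

*(ii) Suppose $(1+c)n\le p\le Cn^2$. If $w_*$ is the smallest critical point in $(-1/\theta_2,-1/\theta_1)$, then $\gamma p^{2/3}(\lambda_n-E_*)\Rightarrow\mathrm{TW}_1$.*

When $p/n$ has a finite limit larger than one, the global law has an atom at $1/3$. Corollary 1.7 describes the two ends of this atom, where the fluctuations have order $n^{-7/6}$. The Tracy–Widom limit of [3] is the case $p\asymp n$, $w_*\in(-1/\theta_1,0)$ of Theorem 1.5.

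### 1.5. Proof strategy

We fix an energy $E$ and count the eigenvalues of $H$ above it. By a Birman–Schwinger argument, this amounts to counting the negative eigenvalues of $A^{-1}$ plus a sum of $p$ rank-one operators. We reveal the points one at a time and move the spectral parameter along a characteristic, so that the resolvent $R$ is nearly a martingale. For characteristic flows see [28, 1], and for their use with dependent coordinates see [23, 24].

Two new arguments replace concentration of quadratic forms.

- For the local law, we follow the operators with kernels $R(x,y)^2$ and $|R(x,y)|^2$. They solve a Riccati equation that preserves the gap in (A3). This is close in spirit to the $T$-equation of [14].
- At the microscopic scale that gap disappears, and we need the eigenvectors to have Gaussian fourth moments. We prove that a weighted norm of the fourth cumulant tensor is nearly a supermartingale, once the tensor is corrected by adapted pair terms. This plays the role of the eigenvector moment flow [7].

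A leave-one-out identity then gives the loop equations, and the theorem of Bourgade and Huang [5] identifies the limit. This last route was taken for covariance matrices in [22].

### 1.6. Notation and organization

An event has *high probability* if its complement has probability $O(p^{-K})$ for every $K$. We write $\xi\prec\xi'$, or $\xi=O_\prec(\xi')$, if $|\xi|\le p^\varepsilon\xi'$ with high probability for every $\varepsilon>0$. The symbol $\lesssim$ hides constants only.

The norms $\|\cdot\|$, $\|\cdot\|_2$ and $\|\cdot\|_1$ of an operator are the operator, Hilbert–Schmidt and trace norms. For functions, $\|\cdot\|$ is the $L^2(\pi)$ norm. We write $B\circ B'$ for the pointwise product of kernels, and $\bar B$ for the conjugate kernel. The projection onto constants is $P$. We put $P^\perp=1-P$ and $g^\perp=P^\perp g$.

Section 2 derives the applications. Section 3 reduces the problem to a finite space. Sections 4 and 5 prove the local law and exclude outliers. Section 6 treats fourth moments, Section 7 derives the loop equations, and Section 8 proves Theorem 1.3.

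## 2. Application to rank correlation matrices

**Proof of Theorem 1.5.** We may take all observations uniform on $[0,1]$. For an ordered $d$-tuple $I$ of distinct indices, let $\varphi_I(x)=1\{x_{i_1}<\dots<x_{i_d}\}$. The range of $A$ lies in the span of these functions; see [15] for the structure of this span.

Each of the kernels $a$ and $M_w$ therefore has the form $\sum c_{II'}\varphi_I(x)\varphi_{I'}(y)$. These kernels are invariant under simultaneous relabeling of the observations. By averaging, we may assume that $c_{II'}$ depends only on the pattern of equalities between $I$ and $I'$.

Hence, with $Z_i=(x_i,y_i)$, their Hoeffding decompositions read
$$\sum_{j\le 2d}\ \sum_{|S|=j}h_j(Z_S),$$
where each $h_j$ is completely degenerate and belongs to a finite-dimensional space of bounded functions that does not depend on $n$. On this space $\|h_j\|_\infty\lesssim\|h_j\|_{L^2}$. The moment inequality for completely degenerate U-statistics [11] gives
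$$\Big\|\sum_{|S|=j}h_j(Z_S)\Big\|_{L^q}\le C_q\,n^{j/2}\|h_j\|_\infty.$$
By orthogonality, the $L^q$ norms of $a(X,Y)$ and $M_w(X,Y)$ are at most $C_q$ times their $L^2$ norms. Relabeling acts transitively on rankings, so $\rho_w$ is constant. This proves (A1) and (A2).

The operator $P^\perp(N\circ N)P^\perp$ commutes with relabeling. Its range is spanned by functions of the relative order of at most $2d$ observations. For large $n$, it thus contains neither the trivial nor the sign representation of $S_n$. Every nonzero eigenvalue consequently has multiplicity at least $n-1$. Since $\|N\circ N\|_2^2=p^2\,\mathbb EN(X,Y)^4\lesssim1$, the norm in (A3) is $O(n^{-1/2})$. ∎

**Proof of Corollary 1.6.** By antisymmetry, the Hoeffding components of $\psi$ and $\varsigma$ of orders zero and one vanish. After relabeling the arguments, the component of order two is
$$g_{13}-g_{14}-g_{23}+g_{24},\qquad g_{ij}=g(x_i,x_j),$$
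with $g$ symmetric, degenerate and nonzero. The relabelings of this function span the irreducible representation $(n-2,2)$, of dimension $n(n-3)/2$. By Schur's lemma, these components contribute $t\Pi$ to $A/p$. Here $\Pi$ is the projection onto that span and $t\asymp n^{-2}$.

Let $\phi$ be a bounded function of a fixed number of arguments, with no Hoeffding component of order below $j$. Orthogonality shows that the average of $|\mathbb E f\phi(x_I)|^2$ over tuples $I$ is $O(n^{-j})\,\mathbb Ef^2$. The Cauchy–Schwarz inequality then yields
$$\|A/p-t\Pi\|\lesssim n^{-5/2}.$$

On $(-1/\max\theta,0)$, the function $w^2\langle M_w^2\rangle$ decreases from $\infty$ to $0$, so $w_*$ exists and is unique. At least $cp$ eigenvalues equal $(1+o(1))\max\theta$. Thus $\langle N^2\rangle=1$ forces $|w_*|\max\theta\le1-c'$. It follows that $\|N\|\lesssim1$ and $N\le o(1)$. The edge is therefore a regular right edge with $k_*=0$, and $\operatorname{Tr}(w_*A)^2\lesssim p$. ∎

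**Proof of Corollary 1.7.** Consider the vector $(\operatorname{sign}(x_i-x_j))_{i<j}$. As computed in [3], its covariance matrix is $\Gamma+\frac13I$, where $\Gamma^2=\frac n3\Gamma$ and $\Gamma$ has rank $n-1$. So $A$ has eigenvalues $\theta_i$ with multiplicities $d_i$, which gives (1.1). With $N_i=w\theta_i/(1+w\theta_i)$, the critical points solve
$$d_1N_1^2+d_2N_2^2=p.$$

For $w>0$ we have $0<N_2<N_1<1$, and there is a unique solution. If $p\le(1-c)n$, then $N_1\le1-c'$. If $p\ge(1+c)n$, then $d_2N_2^2\ge c'p$ and $N_2\le1-c'$. In both cases
$$1-\langle N^3\rangle=\langle N^2(1-N)\rangle\gtrsim1.$$
This is a regular left edge with $k_*=p$.

On $(-1/\theta_2,-1/\theta_1)$, the left side of the critical point equation is convex. Put $\nu=((p-d_1)/d_2)^{1/2}$. When $N_2\in[-\nu,-\nu/2]$, we have $N_1=1+O(n^{-1/2})$. The left side exceeds $p$ at $N_2=-\nu$ and is below $p$ at $N_2=-\nu/2$. The smallest solution lies between these points, and there $\langle N^3\rangle\le n/p+o(1)$. This is a regular right edge with $k_*=n-1$.

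In all cases $\operatorname{Tr}(w_*A)^2$ is polynomially bounded. ∎

## 3. Finite model and resolvent identities

By scaling, reflection and a shift of $b$, we assume that $w_*=\pm1$, $z''(w_*)>0$ and $E_*=0$. We write $M=M_{w_*}$. Then
$$\langle M^2\rangle=1,\qquad \alpha:=\tfrac12z''(w_*)=\langle M^3\rangle-w_*\asymp1.$$

### 3.1. Reduction to a finite space

**Lemma 3.1.** *It suffices to prove Theorem 1.3 in the following setting. The measure $\mu$ is uniform on $L=p^{C_0}$ points, where $C_0$ is a large constant. The $X_i$ are drawn without replacement, $A$ is invertible, and $a(x,x)=b(x)-1$. Uniformly for $|w-w_*|\le c_0$,*
$$\|M_w\|\lesssim1,\qquad \max_{x\ne y}|M_w(x,y)|+\max_x|M_w(x,x)-\langle M_w\rangle|\prec p^{-1/2},\qquad \|P^\perp(M\circ M)P^\perp\|\le1-c.\tag{3.1}$$
*Moreover, $z(w)=-1/w+1+\langle M_w\rangle$ agrees with the original function up to $O(p^{-100})$, and $J$ is unchanged.*

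*Proof.* Draw $L$ i.i.d. points and subsample $p$ of them without replacement. The subsample is i.i.d. with law $\mu$. Let $\hat A$ be the operator on the $L$ points, with the stated diagonal. Let $M^\circ$ be the restriction of the kernel $M_w$ to these points, with diagonal $\rho_w-1$.

Suppose $\|(1+wA)^{-1}\|\le p^C$. Apply Rosenthal's inequality to the integral in the kernel identity $M_w+wAM_w=A$. It shows that $\mathcal E=(1+w\hat A)M^\circ-\hat A$ has entries $O_\prec(p^{C'}L^{-1/2})$, with $C'$ independent of $C_0$. Since
$$(1+w\hat A)(1-wM^\circ)=1-w\mathcal E,$$
the operator $1+w\hat A$ is invertible. The entries of $\hat A(1+w\hat A)^{-1}-M^\circ$ are $O(p^{-200})$ when $C_0$ is large. A net makes this uniform in $w$.

Invertibility on a disc around $w_*$ gives the first bound in (3.1) on a smaller disc. The second bound follows from (A2). For the third, apply the same invertibility argument to the kernel of $P^\perp(M\circ M)P^\perp$, for all $|w|\le(1-c/2)^{-1}$.

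Finally, $J$ counts the poles of $\operatorname{Tr}(M_w-A)=p\,\mathbb E(\rho_w-b)(X)$ inside the circle with diameter $[0,w_*]$. Each eigenvalue contributes residue one. On this circle $\|(1+wA)^{-1}\|\lesssim1+\|A\|$, so the contour integrals of the two models agree. An arbitrarily small change of the diagonal makes $\hat A$ invertible. ∎

We condition on the $L$ points and suppress errors of size $O(p^{-100})$.

**Negligible sets.** The set of sampled points and the diagonal of $\Omega^2$ both have mass at most $p^2/L$. The kernels integrated below are bounded by powers of $p$ that do not depend on $C_0$. We may therefore change them on the diagonal, or in the rows and columns of the sampled points and of $O(1)$ further points. This has a negligible effect on integrals and Hilbert–Schmidt norms, and we do it without comment. In particular, sup norms ignore these points, and $X_{k+1}$ is treated as uniform given the past.

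### 3.2. Resolvents

Put $u_x=(L/p)1_{\{x\}}$, so that $(u_x,Bu_y)=B(x,y)$. For uniform $X$, we have $\mathbb E[g(X)u_Xu_X^{\mathsf T}]=p^{-1}g$, where a function is identified with its multiplication operator. For symmetric kernels, the Schur test gives
$$\|B\circ B'\|\le\max_x\|Bu_x\|\,\max_x\|B'u_x\|.\tag{3.2}$$

Fix a real $E=O(p^{-2/3})$ and define
$$\mathcal L_k=A^{-1}+\frac1{1-E}\sum_{i\le k}u_{X_i}u_{X_i}^{\mathsf T},\qquad R_k(\zeta)=(\mathcal L_k+\zeta)^{-1},\qquad r_k(x)=1-E+R_k(x,x).$$
Then $R_0(w)=M_w$. With $v=R_ku_{X_{k+1}}$, the Sherman–Morrison formula and the Ward identity read
$$R_{k+1}=R_k-\frac{vv^{\mathsf T}}{r_k(X_{k+1})},\qquad \operatorname{Im}R_k=-(\operatorname{Im}\zeta)R_k\bar R_k.\tag{3.3}$$

Let $n_\pm$ count positive and negative eigenvalues. Let $V$ have columns $u_{X_i}$, so that $H=I+V^{\mathsf T}AV$. Taking the two Schur complements of $\begin{pmatrix}A^{-1}&V\\V^{\mathsf T}&E-1\end{pmatrix}$ gives
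$$n_+(H-E)=n_-(\mathcal L_p)-n_-(A)+p.\tag{3.4}$$

Next, combine the resolvent identity for $R_k-M_w$ with (3.3) and exchangeability. For a deterministic operator $B$ and any function $\Phi$ of $\mathcal L_k$, we obtain $\mathbb E[\Xi\Phi]=0$, where
$$\Xi=\langle B(R_k-M_w)\rangle-(w-\zeta)\langle R_kBM_w\rangle+\frac kp\,\frac{(R_{k-1}BM_w)(X_k,X_k)}{r_{k-1}(X_k)}.\tag{3.5}$$
Note that $R_{k-1}u_{X_k}/r_{k-1}(X_k)=R_ku_{X_k}/(1-E)$. So all terms are polynomially bounded when $|\operatorname{Im}\zeta|\ge1/p$. Events of superpolynomially small probability can then be discarded in expectations.

### 3.3. Characteristics

Let $|w-w_*|\le c_1$, where $c_1\ll c_0$ is a small constant. Define $m=m(w)$, $\zeta_k(w)$ and $\tau_k(w)$ by
$$\frac1m=1-E+\langle M_w\rangle,\qquad \zeta_k=w-\frac kpm,\qquad \tau_k=\frac1{|m|^2\langle M_w\bar M_w\rangle}-\frac kp.$$
Then $m'=m^2\langle M_w^2\rangle$, and
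$$\operatorname{Im}m\asymp\operatorname{Im}w,\qquad \operatorname{Im}\zeta_k=\tau_k\operatorname{Im}m,\qquad \tau_k(w)=\tau_k(\operatorname{Re}w)+O(|\operatorname{Im}w|^2).$$
For real $w$, differentiation and $\alpha\asymp1$ give
$$\zeta_k'=\tau_k/\tau_0,\qquad \tau_k'\asymp1,\qquad \tau_0(w_*)=1+O(p^{-2/3}).$$
In particular, for $w-w_*\ge p^{-1/3+\varepsilon}$,
$$\tau_p(w)\asymp w-w_*,\qquad \zeta_p(w)\asymp(w-w_*)^2.\tag{3.6}$$

A *probe based at $x$* is a vector $Bu_x$ with $B\in\{I,M,M^2,\operatorname{Re}M_w,\operatorname{Im}M_w\}$. It is *unsampled* if $x$ has not yet been drawn. Products of operators $M_{w'}$ are divided differences of $w'\mapsto M_{w'}$. By Cauchy's formula, every fixed such product satisfies the second bound in (3.1) and has bounded diagonal.

## 4. Strong local law

For $\operatorname{Im}w>0$ and $\tau=\tau_k(w)>0$, put
$$\eta=\operatorname{Im}\zeta_k,\qquad \Psi=(p\tau)^{-1/2},\qquad \mathfrak n=p\tau(\operatorname{Im}m)^2.$$
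We will often use $\Psi/\eta=\mathfrak n^{-1/2}/\tau$ and $(p\eta)^{-1}=\Psi\mathfrak n^{-1/2}$.

**Proposition 4.1.** *Suppose $\mathfrak n\ge p^\varepsilon$, and let $R=R_k(\zeta)$ with $\zeta=\zeta_k(w)+O(1/p)$. With high probability, all probes satisfy $\|Rf\|^2\lesssim1/\tau$ and $|(f,Rg)|\lesssim1$. For unsampled probes,*
$$(f,(R-M_w)g)\prec\Psi.$$
*Moreover,*
$$\|P^\perp(R\circ R)P^\perp\|\lesssim1+O_\prec(\mathfrak n^{-1/2}/\tau).$$

*Proof.* Put $T_k=R_k(\zeta_k)$. Fix $\sigma\ll\varepsilon$. We write $\mathfrak e=\mathfrak e_k$ for $p^{C\sigma}\mathfrak n^{-1/2}$, where the absolute constant $C$ may increase. Thus $\mathfrak e\ll1$, and $\sum_{j\le k}\mathfrak e_j/(p\tau_j)\lesssim\mathfrak e_k$.

*Step 0: stopping.* Let $I_k(f,g)$ be the sum of the increments of $(f,T_jg)$ up to time $k$. We omit the at most two steps at which a base point of $f$ or $g$ is drawn. We stop when $|I_k(f,g)|>p^\sigma\Psi_k$ for some pair of probes. Before this time, (3.1) and (3.3) give
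$$\|T_kf\|^2\lesssim\tau^{-1},\qquad |(f,T_kg)|\lesssim\begin{cases}p^\sigma\Psi&\text{for distinct base points,}\\1&\text{otherwise.}\end{cases}\tag{4.1}$$
For unsampled $x$, they also give
$$\delta(x):=r_k(x)-1/m=O(p^\sigma\Psi),\qquad |m|^2\|T_ku_x\|^2=(1+O(\mathfrak e))/\tau.\tag{4.2}$$

For unsampled probes these bounds are immediate, since $p^\sigma\Psi\ll\operatorname{Im}m$. When the base point $x$ of $f$ is drawn, (3.3) changes $T_kf$ by a bounded multiple of $T_ku_x$. This preserves (4.1) and the bound $|\operatorname{Im}(f,T_kf)|\lesssim\operatorname{Im}m$, up to constants. Later changes are controlled by $I_k$.

A change of $O(1/p)$ in $\zeta$ alters $(f,T_kg)$ by $O(\Psi^2)$. So the same bounds hold for $R=R_k(\zeta_{k+1})$, around which we expand. With $X=X_{k+1}$ and $v=Ru_X$,
$$T_{k+1}=R+\Delta^+,\qquad T_k=R+\Delta^-,$$
$$\Delta^+=-\frac{vv^{\mathsf T}}{r(X)},\qquad \Delta^-=-\frac mpR\Big(1+\frac mpR\Big)^{-1}R.$$
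Let $\mathbb E_k$ denote expectation given $X_1,\dots,X_k$. Then
$$\mathbb E_k(\Delta^+-\Delta^-)=\frac1pRDR,\qquad D=m\Big(1+\frac mpR\Big)^{-1}-\frac1r=m^2\delta+O\Big(\frac{p^{2\sigma}}{p\eta}\Big).\tag{4.3}$$
The error is in operator norm, and $\|D\|\lesssim p^\sigma\Psi$.

The conclusion of each step below is added to the stopping rule for the later steps.

*Step 1: squares of the kernel.* Let $(Z_k,c_Z)$ be either $(T_k\circ T_k,m^2)$ or $(T_k\circ\bar T_k,|m|^2)$. The terms quadratic in $\Delta^+$ have conditional mean $p^{-1}(c_ZZ_k^2+O(\mathfrak e/\tau^2))$. By (3.2) and (4.3), all other terms have conditional mean $O(\mathfrak e/(p\tau^2))$.

The kernel $R\circ(vv^{\mathsf T})$ is $R$ multiplied on both sides by the function $v$. Hence the random part of the increment has norm at most
$$C\|v\|_\infty^2(\|R\|+\|v\|^2)\lesssim p^{2\sigma}\Psi^2/\eta.$$
The matrix Azuma inequality [27] yields, with high probability,
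$$Z_k=Z_0+\frac{c_Z}p\sum_{j<k}Z_j^2+O(\mathfrak e_k/\tau_k).$$

Put $y=\|P^\perp ZP^\perp\|$ and $y'=\|P^\perp ZP\|$. By (3.2) and (4.2), $|m|^2\|Z\|\le(1+\mathfrak e)/\tau$. Therefore
$$y_k\le y_0+\frac{|m|^2}p\sum_{j<k}(y_j^2+y_j'^2)+\frac{\mathfrak e_k}{\tau_k},$$
$$y_k'\le y_0'+\frac1p\sum_{j<k}\Big(|m|^2y_j+\frac{1+\mathfrak e_j}{\tau_j}\Big)y'_j+\frac{\mathfrak e_k}{\tau_k}.$$
Initially $y_0'\prec p^{-1/2}$. If $c_1$ is small, (3.1) and (3.2) also give $|m|^2y_0\le1-c/2$.

As long as $p^{-1}\sum_jy_j$ is bounded, the second inequality has propagator $O(\tau_j/\tau_k)$. This gives $y'_k\lesssim\mathfrak e_k/\tau_k$. For the first inequality, compare $y_k$ with the bounded supersolution $y_0/(1-|m|^2y_0k/p)$. By Gronwall's lemma, the excess over it is $O(\mathfrak e_k/\tau_k)$, and $p^{-1}$ times the sum of these excesses is $o(1)$. Induction on $k$ now gives
$$y_k\lesssim1+\frac{\mathfrak e_k}{\tau_k},\qquad y_k'\lesssim\frac{\mathfrak e_k}{\tau_k},\qquad \frac1p\sum_{j\le k}(y_j+y'_j)\lesssim1.\tag{4.4}$$
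From now on, $y$ and $y'$ denote the maxima over the two choices of $Z$.

*Step 2: fourth powers.* Put $\Lambda_k(f)=\int|T_kf|^4d\pi$ and $\Lambda^*=\Psi^2/\tau$. We claim that
$$\Lambda_k(f)\prec\Lambda^*_k.\tag{4.5}$$
Let $h=Rf$, so that $\Delta^+f=-h(X)v/r(X)$. The terms linear in $\Delta^\pm$ have size $O(\mathfrak e\Lambda^*)$. Their conditional mean and variance are bounded, up to constants, by
$$p^{-1}\|h^3\|\,\|RDh\|\lesssim\frac{\mathfrak e\Lambda^*}{p\tau},\qquad p^{-1}\|h\|_\infty^2\|R\|^2\|h^3\|^2\lesssim\frac{(\mathfrak e\Lambda^*)^2}{p\tau},$$
respectively. The terms quadratic in $\Delta^+$ have size $O(p^{C\sigma}\Lambda^*/(p\tau))$. Their conditional mean is
$$\frac1p\Big[4|m|^2\big(|h|^2,(R\circ\bar R)|h|^2\big)+2\operatorname{Re}m^2\big(h^2,(R\circ R)\bar h^2\big)\Big]+O\Big(\frac{\mathfrak e\Lambda^*}{p\tau}\Big).$$
Split $|h|^2$ and $h^2$ with $P$ and $P^\perp$. The projection onto constants has squared norm at most $\|h\|^4/p$. So the last display is at most a constant times
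$$p^{-1}(y+y')\Lambda_k(f)+\Lambda^*/(p\tau).$$
All remaining terms are $O(\mathfrak e\Lambda^*/(p\tau))$.

Since $\Lambda_0\prec1/p$, Freedman's inequality [25], Gronwall's lemma and (4.4) prove (4.5) for unsampled probes. When the base point $x$ is drawn, $\Lambda(f)$ becomes $O(\Lambda(f)+\Lambda(u_x))$. The same argument continues from there.

*Step 3: the diagonal.* Write $\delta=\bar\delta+\delta^\perp$, where $\bar\delta$ is the mean. The increment of $\delta$ has random part $-v^2/r(X)$. By (4.3), its conditional mean is
$$\frac1p\Big[m^2(R\circ R)\delta+O\Big(\frac{p^{2\sigma}}{p\eta\tau}\Big)\Big].$$

By (4.5), $\|v^2\|_{L^2(\mu)}\prec\Psi^2$. The drift of $\delta^\perp$ has norm at most
$$Cp^{-1}\big(y\|\delta^\perp\|_{L^2(\mu)}+\mathfrak e\Psi/\tau\big).$$
Azuma's inequality in Hilbert space [26] and (4.4) give $\|\delta^\perp\|_{L^2(\mu)}\prec\Psi$.

The random part of the increment of $\bar\delta$ is $-R^2(X,X)/(pr(X))$. It has size $O(1/(p\tau))$. Since $R^2(x,x)=((R\circ R)1)(x)$, its standard deviation is $O(\mathfrak e/(p\tau))$ by (4.4). The drift is at most
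$$\frac{(1+\mathfrak e)|\bar\delta|+\mathfrak e\Psi}{p\tau}.$$
We have $\bar\delta_0=0$, and $\mathfrak e\Psi$ is proportional to $1/\tau$. Freedman's inequality and the propagator $O(\tau_j/\tau_k)$ therefore give $|\bar\delta|\lesssim\mathfrak e\Psi$, a logarithm being absorbed in $\mathfrak e$. Altogether,
$$\|\delta\|_{L^2(\mu)}\prec\Psi.\tag{4.6}$$

*Step 4: conclusion.* The increments of $I_k(f,g)$ have size $O(p^{2\sigma}\Psi^2)$. By (4.5), their conditional variance is $O_\prec(\Psi^2/(p\tau))$. By (4.3), (4.5) and (4.6), their conditional mean is at most a constant times
$$\frac1p\Big[\|(Rf)(Rg)\|\,\|\delta\|+\frac{p^{2\sigma}}{p\eta\tau}\Big]\prec\frac{\Psi}{p\tau}.$$
Freedman's inequality gives $I_k(f,g)\prec\Psi_k$. This improves the bound in the stopping rule, so with high probability we never stop. Since $\sigma$ is arbitrary, the proposition follows. ∎

## 5. Estimates outside the spectrum

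In this section $w$ is real, $|w-w_*|\le c_1/2$, and $\tau=\tau_k(w)\ge p^{-1/3+\varepsilon}$. We keep $\Psi=(p\tau)^{-1/2}$ and put $\mathfrak k=p\tau^3$, so that $\Psi/\tau=\mathfrak k^{-1/2}$.

**Proposition 5.1.** *With high probability, simultaneously for all such $w$ and $k$,*
$$\|R_k(\zeta_k(w))\|\lesssim\tau^{-2}.$$

*Proof.* Put $x_0=\zeta_k(w)$. Since $\zeta_k'(w)\asymp\tau$ and $\zeta_k''=O(1)$, the map $\zeta_k$ has an analytic inverse $\tilde w(\zeta)$ on $|\zeta-x_0|\le c\tau^2$.

Let $\eta=p^\sigma\Psi\tau$ with $\sigma\ll\varepsilon$, and take $\zeta=x_0+i\eta$ or $\zeta=x_0+2i\eta$. Proposition 4.1 applies to $\tilde w=\tilde w(\zeta)$, with $\mathfrak n\asymp p^{2\sigma}$. We first improve the bound on $\bar\delta=\langle R_k(\zeta)-M_{\tilde w}\rangle$ by a recursive moment estimate, as in [20].

Use (3.5) with $B=I$, and put $g(x)=(R_{k-1}M_{\tilde w})(x,x)$. Adding a point changes the normalized traces by $O(\Psi^2)$, and $\tilde w-\zeta=km/p$. Hence
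$$\Xi=\zeta_k'(\tilde w)\,\bar\delta+\frac kp\big(mg^\perp-m^2\langle M_{\tilde w}^2\rangle r_{k-1}^\perp\big)(X_k)+O_\prec(\Psi^2).$$
The middle term is $O_\prec(\Psi)$ and has conditional mean zero. Choose $\Phi=|\bar\delta|^{2q}/\bar\delta$ for a fixed integer $q$. This gives
$$\tau\,\mathbb E|\bar\delta|^{2q}\prec\Psi^2\,\mathbb E(|\bar\delta|+\Psi^2)^{2q-1}+\Psi^3\,\mathbb E(|\bar\delta|+\Psi^2)^{2q-2}.$$
By the inequalities of Young and Markov, $\bar\delta\prec\Psi\mathfrak k^{-1/4}$.

Let $\ell$ run over the eigenvalues of $\mathcal L_k$, and consider
$$S(\eta)=-\frac{\operatorname{Im}\langle R_k(x_0+i\eta)\rangle}{\eta}=\frac1p\sum_\ell\frac1{(\ell+x_0)^2+\eta^2}.$$
The function $1/m(\tilde w(\zeta))$ is real on the real axis and varies by $O(\tau)$ on the disc. Its third derivative near $x_0$ is therefore $O(\tau^{-5})$. Consequently, with high probability,
$$S(\eta)-S(2\eta)=O(\eta^2\tau^{-5})+O_\prec(\Psi\mathfrak k^{-1/4}/\eta)=o\big(1/(p\eta^2)\big).$$
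Every eigenvalue contributes positively to this difference. One with $|\ell+x_0|\le\eta$ would contribute at least $3/(10p\eta^2)$, so there is none.

The argument also works on a slightly larger range of $w$. Apply it to a polynomially fine net. The image of $[w-c\tau,w+c\tau]$ under $\zeta_k$ contains an interval of radius $c'\tau^2$ around $x_0$, which proves the claim. ∎

**Corollary 5.2.** *Let $R=R_k(\zeta)$ with real $\zeta=\zeta_k(w)+O(1/p)$. The bounds for probes in Proposition 4.1 hold for $R$. With high probability, for $B\in\{I,M\}$ and unsampled $x$,*
$$|(R^2B)(x,x)-\langle R^2B\rangle|\lesssim\frac{\mathfrak k^{-1/5}}\tau,\qquad \|P^\perp(R\circ R)P^\perp\|\lesssim1+\frac{\mathfrak k^{-1/5}}\tau.\tag{5.1}$$

*Proof.* For $\Psi\le\vartheta\ll\tau$, put $\tilde R=R_k(\zeta_k(w+i\vartheta))$. By Proposition 5.1, $R=\tilde R(1+O(\vartheta/\tau))$, where all factors commute. Taking $\vartheta=p^\sigma\Psi$ gives the bounds for probes.

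Now take $\vartheta=\tau\mathfrak k^{-1/4}$, for which $\mathfrak n\asymp\mathfrak k^{1/2}$. The second bound in (5.1) follows from Proposition 4.1 and (3.2). For the first, the Ward identity gives
$$(R^2B)(x,x)=-\frac{\operatorname{Im}(\tilde RB)(x,x)}{\operatorname{Im}\zeta_k(w+i\vartheta)}+O(\vartheta/\tau^2).$$
The numerator is independent of $x$ up to $O_\prec(\Psi)$, and the denominator has order $\vartheta\tau$. Both errors are $O_\prec(\mathfrak k^{-1/4}/\tau)$. ∎

Fix from now on $w'=w_*+c_1/2$. Then $\tau_k(w')\asymp1$ for all $k\le p$.

**Corollary 5.3.** *With high probability,*
$$n_+(H-E)=k_*+\#\{\text{eigenvalues of }-\mathcal L_p\text{ in }(0,\zeta_p(w'))\}.$$

*Proof.* We follow $n_-(\mathcal L_k+\zeta_k(w'))$ as $k$ increases. Moving the spectral parameter by $O(1/p)$ does not change it, by Proposition 5.1. Adding a point lowers it by one exactly when $r_k(X_{k+1})<0$. By Corollary 5.2, this quantity has the sign of $w_*$. Hence
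$$n_-(\mathcal L_p+\zeta_p(w'))=n_-(A^{-1}+w')-p\,1_{w_*<0}.$$
Also $n_-(A^{-1}+w')-n_-(A)=-w_*J$. Now use (3.4). ∎

Let $\varepsilon_0>0$ be small, and define
$$\mathcal D=\{\zeta:|\zeta|\le p^{-2/3+\varepsilon_0},\ |\operatorname{Im}\zeta|\ge p^{-2/3-\varepsilon_0}\}.$$
We write $\psi=p^{-1/3+C\varepsilon_0}$, where $C$ may increase. Apply Corollary 5.2 with $w=w_*+p^{-1/3+\varepsilon_0}$, and use the resolvent identity and (3.6). With high probability, for $k\ge p-2$, all $\zeta\in\mathcal D$ and unsampled probes,
$$|(f,(R_k(\zeta)-M)g)|\le\psi,\qquad \|R_k(\zeta)f\|^2\le p\psi^2.\tag{5.2}$$

## 6. Fourth moments

Let $\operatorname{Cov}$ denote covariance over a uniform point $X$, with the sample held fixed. It is bilinear, with no complex conjugation.

**Proposition 6.1.** *There is $c_2>0$ such that the following holds for all sufficiently small $\varepsilon_0$. Let $B\in\{I,M\}$ and $\zeta,\hat\zeta\in\mathcal D$, and put $R=R_{p-1}(\zeta)$ and $\hat R=R_{p-1}(\hat\zeta)$. Then*
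$$\mathbb E\Big|\operatorname{Cov}\big(R(X,X),(\hat RB)(X,X)\big)-\frac2p\langle R\hat RB\rangle\Big|\le p^{-2/3-c_2}.$$

*Proof.* Choose constants $\varepsilon_0\ll\varepsilon_1\ll\varepsilon_2\ll1$. The vector $\xi=\sqrt p\,u_X$ is isotropic. Define the four-tensor
$$\kappa=\mathbb E[\xi\otimes\xi\otimes\xi\otimes B\xi]-I_{12}B_{34}-I_{13}B_{24}-I_{23}B_{14},$$
where subscripts indicate tensor legs. For symmetric $G$ and $\hat G$,
$$p^{-2}(\kappa,G\otimes\hat G)=\operatorname{Cov}\big(G(X,X),(\hat GB)(X,X)\big)-\frac2p\langle G\hat GB\rangle.\tag{6.1}$$

*Step 1: a positive weight.* In Steps 1–3 we use the notation $T_k,R,v,D$ of Section 4 along the real characteristic $w=w_*+p^{-1/3+\varepsilon_2}$. Primes refer to the characteristic $w'$. We stop if an estimate from Section 5 fails. Set
$$F_k=T_k-T'_k,\qquad F=R-R'=(\zeta_{k+1}(w')-\zeta_{k+1}(w))RR'.$$
The scalar factor has order one. By Proposition 5.1, no eigenvalue of $-\mathcal L_k$ lies between the two spectral parameters. Hence $F\ge0$, and likewise $F_k\ge0$. We now write $\Delta^+=F_{k+1}-F$ and $\Delta^-=F_k-F$.

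For a symmetric operator $G$, let
$$\|G\|_*=p\max|(f,Gg)|+\sqrt p\,\max\|Gf\|,$$
where the maxima are over unsampled probes with distinct base points. This norm dominates $\|G\|_2$. Section 5 gives
$$\|F\|\lesssim\tau^{-2},\qquad \|F\|_*\prec(p/\tau)^{1/2},\qquad \|\Delta^\pm\|_*\prec\tau^{-1}.$$
Moreover, (5.1) holds with $F$ in place of $R$, with an additional $O(\tau^{-1/2})$ in the second bound. For the first bound, expand $F^2$ and use that $RR'$ is a bounded multiple of $R-R'$. For the second, use (3.2).

*Step 2: the corrected tensor.* For a pair $e$ of legs, let $\kappa[G]_e$ be the matrix obtained by contracting these legs with $G$. Define
$$\kappa_k=\kappa-\sum_eI_e\otimes Y_k^e,\qquad Y^e_0=0,\qquad Y^e_{k+1}=Y^e_k+\frac{m^2}{2p^2}\kappa_k[F^2]_e.$$
Here $Y^e$ acts on the complementary pair $\bar e$.

Up to $O(\|F\|^2)$, the matrix $\kappa[F^2]_e$ is a multiplication operator, possibly composed with $B$. Its multiplier is $p$ times the centered diagonal of $F^2$ or of $F^2B$. In the recursion we set this multiplier to zero at the sampled points, which is a negligible change. Then $\|\kappa[F^2]_e\|\lesssim p\mathfrak k^{-1/5}/\tau$. Furthermore,
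$$\kappa_k[F^2]_e=\kappa[F^2]_e-(\operatorname{Tr}F^2)Y^e_k-\operatorname{Tr}(F^2Y_k^{\bar e})I+O\big(\|F\|^2\max_{e'}\|Y^{e'}_k\|\big).$$

Put $t=m^2\operatorname{Tr}F^2/(2p^2)\ll1$. The second and third terms replace $\|Y^e\|$ by at most $(1-t)\|Y^e\|+t\|Y^{\bar e}\|$. So they do not increase the maximum over $e$. Summing the other contributions, we get
$$\max_{e,k}\|Y^e_k\|\lesssim p^{-3\varepsilon_2/5},\qquad \|Y_{k+1}^e-Y_k^e\|\lesssim\frac1{p\tau}.\tag{6.2}$$

For symmetric $G_1,\dots,G_4$, placed on the legs in any order, we have
$$|(\kappa_k,(G_1\otimes G_2\otimes G_3\otimes G_4)\kappa_k)|\lesssim\|G_1\|_2\|G_2\|_2\|G_3\|_*\|G_4\|_*.\tag{6.3}$$
Indeed, $\kappa_k$ is the fourth moment tensor minus six tensors $I_e\otimes Y$ with $\|Y\|\lesssim1$. There are three kinds of terms.

- Two moment tensors give $\mathbb E\prod_i(\xi,G_i\xi')$, with independent $\xi,\xi'$ and with $B$ inserted on one leg. We use Cauchy–Schwarz on two factors and sup bounds on the others.
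- A moment tensor and a pair tensor are treated in the same way, starting from the bound $C\,\mathbb E\prod_i\|G_i\xi\|$.
- Two pair tensors give traces bounded by $C\prod_i\|G_i\|_2$.

The same bound holds if either copy of $\kappa_k$ is replaced by $I_e\otimes Y$, with an additional factor $\|Y\|$.

*Step 3: a near supermartingale.* Let $\mathcal N_k=(\kappa_k,F_k^{\otimes4}\kappa_k)$. We claim that
$$\mathbb E_k\mathcal N_{k+1}\le\Big(1+\frac Cp\big(\tau^{-1/2}+\mathfrak k^{-1/5}\tau^{-1}\big)\Big)\mathcal N_k+O_\prec(p\tau^{-5/2}).\tag{6.4}$$
Expand $\mathcal N_{k+1}-\mathcal N_k$ around $F$ and $\kappa_k$, and put $\mathcal N=(\kappa_k,F^{\otimes4}\kappa_k)$. Call a term *small* if it is $O_\prec(p\tau^{-5/2})$.

By (6.2), (6.3) and $\tau\ge p^{-1/3}$, the terms of order three or four in $\Delta^\pm$ are small. So are the terms containing an increment of $Y$ together with another increment. Four contributions remain.

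(a) *Terms linear in $\Delta^\pm$.* The conditional mean of $\Delta^+-\Delta^-$ is $p^{-1}(RDR-R'D'R')$. Up to Hilbert–Schmidt norm $O_\prec(1/(p\tau))$, this equals $p^{-1}FDF$, and that error gives a small term. Since $\pm FDF\le\|D\|\|F\|F$ and $\|D\|\prec\Psi$, the rest is $O_\prec(\mathfrak k^{-1/2}/(p\tau))\,\mathcal N$.

(b) *Terms quadratic in $\Delta^-$.* We have $\Delta^-=-mF^2/p$ up to Hilbert–Schmidt norm $O_\prec(\tau^{-1/2})$. The error gives a small term. The main term is nonnegative and is subtracted, so we discard it.

(c) *Terms quadratic in $\Delta^+$.* Put $\phi=Fu_X$. Then $\Delta^+=-m\phi\phi^{\mathsf T}$ up to Hilbert–Schmidt norm $O_\prec(\tau^{-1/2})$. Write $\|Y\|_F=\|F^{1/2}YF^{1/2}\|_2$. Up to small terms, this contribution is
$$m^2\sum_e\mathbb E_k\|\kappa_k[\phi\phi^{\mathsf T}]_e\|_F^2.$$
We split it into the squared mean and the variance. The mean of $\phi\phi^{\mathsf T}$ is $F^2/p$. The vectors $(F^{1/2}u_x)^{\otimes2}$ have Gram kernel $F\circ F$, so their covariance has norm $p^{-1}\|P^\perp(F\circ F)P^\perp\|$. The contribution is therefore at most
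$$\frac{m^2}{p^2}\sum_e\|\kappa_k[F^2]_e\|_F^2+\frac Cp\|P^\perp(F\circ F)P^\perp\|\,\mathcal N.$$

(d) *Terms linear in the increment of $Y$.* These equal $-m^2p^{-2}\sum_e\|\kappa_k[F^2]_e\|_F^2$. They cancel the first term in (c).

Finally, $(\mathcal N-\mathcal N_k)/(p\tau)$ is small by (6.3). This proves (6.4).

The rates in (6.4) have a bounded sum, and $\mathcal N_0\prec p^2$. The stopped variable is polynomially bounded, and stopping has superpolynomially small probability. Hence, on an event $\mathcal G$ of high probability,
$$\mathbb E[\mathcal N_{p-1}1_{\mathcal G}]\prec p^2\tau_p(w)^{-3/2}\le p^{5/2}.\tag{6.5}$$

*Step 4: the microscopic scale.* We return to $R=R_{p-1}(\zeta)$ with $\zeta\in\mathcal D$. For $j=1,2$, let $x_j=\zeta_{p-1}(w_*+jp^{-1/3+\varepsilon_1})$ and $S_j=R_{p-1}(x_j)$. By (3.6), $x_1\asymp x_2\asymp x_2-x_1\asymp p^{-2/3+2\varepsilon_1}$. Linear interpolation gives
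$$R=\beta_1S_1+\beta_2S_2+G,\qquad G=(x_1-\zeta)(x_2-\zeta)RS_1S_2,\qquad \beta_j=O(1).$$
Define $\hat G$ from $\hat R$ in the same way.

By Corollary 5.2, the centered diagonals of $S_j$ and $S_jB$ are $O_\prec(p^{-1/3-\varepsilon_1/2})$, and $\|S_j\|_2\lesssim p^{2/3-\varepsilon_1/2}$. In view of (5.2), replacing $R,\hat R$ by $G,\hat G$ in the proposition costs $O(p^{-2/3-\varepsilon_1/3})$.

Let $x_0$ and $x'$ be the two spectral parameters in $F_{p-1}$. All these operators commute, and
$$F_{p-1}^{-1}G=\frac{(x_1-\zeta)(x_2-\zeta)}{x'-x_0}\,R\,\big(1+(x_0-x_1)S_1\big)\big(1+(x'-x_2)S_2\big).$$
By Proposition 5.1 and (5.2),
$$\|F_{p-1}^{-1}G\|_2\le p^{C\varepsilon_2},\qquad \|G\|_1\le p^{2/3+4\varepsilon_1}.$$
The same bounds hold for $\hat G$. The Cauchy–Schwarz inequality and (6.2) now give
$$|(\kappa,G\otimes\hat G)|\lesssim p^{C\varepsilon_2}\mathcal N_{p-1}^{1/2}+p^{4/3+8\varepsilon_1-3\varepsilon_2/5}.$$
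By (6.5), the first term has expectation $O_\prec(p^{5/4+C\varepsilon_2})$. The proposition follows from (6.1), with $c_2=\varepsilon_1/4$. ∎

## 7. Loop equations

In this section we write $w=w_*$, so that $w^2=1$. Put $\lambda=\alpha^{1/3}p^{-2/3}$ and
$$s(\omega)=s_E(\omega)=-\lambda p\big(1-E-w+\langle R_p(\lambda\omega-E)\rangle\big).\tag{7.1}$$
This is a real constant plus $\sum_\chi(\chi-\omega)^{-1}$. The poles are $\chi=(E-\ell)/\lambda$, where $\ell$ runs over the eigenvalues of $\mathcal L_p$.

**Proposition 7.1.** *Fix $l\ge0$, and let $\varepsilon_0$ be small enough. Uniformly for $|\omega_j|\le p^{\varepsilon_0/2}$ and $|\operatorname{Im}\omega_j|\ge p^{-\varepsilon_0/2}$,*
$$\mathbb E\Big[\big(s(\omega_0)^2+s'(\omega_0)-\omega_0\big)\prod_{j=1}^ls(\omega_j)\Big]+2\sum_{j=1}^l\mathbb E\Big[\partial_{\omega_j}\frac{s(\omega_0)-s(\omega_j)}{\omega_0-\omega_j}\prod_{i\ge1,\,i\ne j}s(\omega_i)\Big]=O(p^{-c_2/2}).\tag{7.2}$$

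*Proof.* Write $R=R_{p-1}(\zeta)$, $r=r_{p-1}$ and $X=X_p$. Define
$$\delta=r-w,\qquad g(x)=(RM)(x,x),\qquad \beta=\langle M(R-M)\rangle,\qquad W=w\bar\delta-\beta,$$
where $\bar\delta$ is the mean of $\delta$. By (5.2), $\delta$, $g^\perp$ and $\beta$ are $O(\psi)$. A subscript $j\ge 1$ now denotes evaluation at $\zeta_j=\lambda\omega_j-E$, and $\zeta=\lambda\omega_0-E$.

Put $\Phi=\prod_{j=1}^l\bar\delta_j$, and let $\Phi^{(j)}$ be the product with the $j$-th factor omitted. Let $\Phi^+$ be the same product as $\Phi$ for $\mathcal L_p$. By (3.3),
$$\Phi^+=\Phi-\frac wp\sum_jR_j^2(X,X)\,\Phi^{(j)}+O(\psi^{l+2}).\tag{7.3}$$

First use (3.5) with $B=M$ and $k=p$. Up to $O(\psi^2)$, the quantity $\Xi$ equals $\beta-\langle M^3\rangle\bar\delta$ plus a term of size $O(\psi)$ with conditional mean zero. Since $\beta-\langle M^3\rangle\bar\delta=-(W+\alpha\bar\delta)$, we obtain, for every $l$,
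$$\mathbb E[(W+\alpha\bar\delta)\Phi]=O(\psi^{l+2}).\tag{7.4}$$

Next use (3.5) with $B=I$. We have $\langle R-M\rangle=\bar\delta+E$, $\langle RM\rangle=1+\beta$ and $1/r=w-\delta+w\delta^2+O(\psi^3)$. These give $\Xi=\Xi_1+\Xi_2+O(\psi^3)$, where
$$\Xi_1=(wg^\perp-\delta^\perp)(X),$$
$$\Xi_2=E+\zeta+\big(w\delta^2-(\beta+g^\perp)\delta\big)(X)-p^{-1}\big(R(w-M)R\big)(X,X).$$
The first term is $O(\psi)$ with conditional mean zero, and the second is $O(\psi^2)$. By (7.3),
$$\mathbb E[\Xi_2\Phi]-\frac wp\sum_j\mathbb E\big[\operatorname{Cov}(\Xi_1,R_j^2(X,X))\,\Phi^{(j)}\big]=O(\psi^{l+3}).$$

The resolvent identity gives
$$\langle(w-M)RR_j\rangle=-\frac{W-W_j}{\zeta-\zeta_j},\qquad \langle(w-M)R^2\rangle=-W'.$$
By Proposition 6.1, up to errors of $L^1$ norm $O(p^{-2/3-c_2}+\psi^3)$,
$$\mathbb E_{p-1}\Xi_2=E+\zeta+\bar\delta W-\frac{W'}p,\qquad \operatorname{Cov}(\Xi_1,R_j(X,X))=\frac{2w}p\,\frac{W-W_j}{\zeta-\zeta_j}.$$
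Since $R_j^2=-\partial_{\zeta_j}R_j$, Cauchy's estimate inside $\mathcal D$ yields
$$\mathbb E\Big[\Big(E+\zeta+\bar\delta W-\frac{W'}p\Big)\Phi\Big]+\frac2{p^2}\sum_j\mathbb E\Big[\partial_{\zeta_j}\frac{W-W_j}{\zeta-\zeta_j}\,\Phi^{(j)}\Big]=O(p^{-c_2}\psi^{l+2}).$$

This expression is linear in $W$. By (7.4) and Cauchy's estimate, we may replace $W$ by $-\alpha\bar\delta$ at a cost $O(\psi^{l+3})$. Passing from $\mathcal L_{p-1}$ to $\mathcal L_p$ changes $\bar\delta$ by $O(\psi^2)$ and has the same cost. Finally, multiply by $-\alpha^{-1}(-\lambda p)^{l+2}$ and use $\lambda^3p^2=\alpha$. This gives (7.2). ∎

**Lemma 7.2.** *For fixed $\omega\notin\mathbb R$ and $E=O(p^{-2/3})$, we have $s_E(\omega)-s_0(\omega)\to0$ in $L^2$.*

*Proof.* A superscript $(i)$ means that $X_i$ is removed from the sample. Differentiating (7.1) and using (3.3), we find
$$-\frac{\partial_Es_E(\omega)}{\lambda p}=-1+\langle R_p^2\rangle-\frac1p\sum_i\frac{(R^{(i)})^2(X_i,X_i)}{r^{(i)}(X_i)^2}=-\frac1p\sum_iQ_i+O(p^{C\varepsilon_0}),$$
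where
$$Q_i=(R^{(i)})^2(X_i,X_i)-\langle(R^{(i)})^2\rangle=O(p\psi^2).$$
Each $Q_i$ has conditional mean zero over $X_i$.

By (3.3) and (5.2), removing $X_1$ changes $R^{(2)}(X_2,X_2)$ and $\langle R^{(2)}\rangle$ by $O(\psi^2)$. By Cauchy's estimate, it changes $Q_2$ by $O(p^{C\varepsilon_0})$. Hence $\mathbb EQ_1\bar Q_2=O(p^{1/3+C\varepsilon_0})$, and so
$$\|\partial_Es_E(\omega)\|_{L^2}\le p^{1/2+C\varepsilon_0}.$$
Integrating over an interval of length $O(p^{-2/3})$ proves the lemma. ∎

## 8. Edge universality for $H$

We use the following special case of [5, Theorem 1.12], with $\beta=1$.

**Theorem (Bourgade and Huang).** *Let $s_p(\omega)$ be a real random constant plus a finite random sum $\sum_\chi(\chi-\omega)^{-1}$ with real poles, and suppose it has finite moments of all orders. Suppose that, for every $l$, the left side of (7.2) tends to zero uniformly on compact subsets of $\mathbb C\setminus\mathbb R$. Then the poles converge in distribution, in the vague topology, to the $\mathrm{Airy}_1$ point process.*

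**Proof of Theorem 1.3.** By Proposition 7.1, this theorem applies to $s_E$ whenever $E=O(p^{-2/3})$. It remains to control the poles far to the right and to combine several energies.

For the first task we use a moment argument from [6]. Let $\omega=x+i$ with $|\omega|\le p^{\varepsilon_0/2}$, and put $\mathcal P=s(\omega)^2-\omega$. By linearity, (7.2) applies with the test polynomial $\mathcal P\bar{\mathcal P}^2$ in $s(\omega)$ and $s(\bar\omega)$. The first and second derivatives and divided differences that appear are $O(\operatorname{Im}s)$. For small $\varepsilon_0$, we get
$$\mathbb E|\mathcal P|^4\lesssim1+\mathbb E\big[|\mathcal P|^3\operatorname{Im}s+|\mathcal P|^2|s|\operatorname{Im}s\big].\tag{8.1}$$
For fixed $x$, we have $|s|\lesssim1+|\mathcal P|^{1/2}$. So (8.1) shows that $s(\omega)$ is tight.

For $x\ge1$, one of $|s\pm\sqrt\omega|$ is at most $|\mathcal P|/\sqrt x$. Thus
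$$\operatorname{Im}s\lesssim\frac{1+|\mathcal P|}{\sqrt x},\qquad |s|\lesssim\sqrt x+\frac{|\mathcal P|}{\sqrt x}.$$
For large $x$, (8.1) then gives $\mathbb E|\mathcal P|^4\lesssim1$ and $\mathbb E(\operatorname{Im}s)^4\lesssim x^{-2}$. A pole in $[x,x+1]$ forces $\operatorname{Im}s\ge1/2$, so this event has probability $O(x^{-2})$.

By Proposition 5.1 and (3.6), with high probability there are no poles between $p^{\varepsilon_0/2}/2$ and $(\zeta_p(w')+E)/\lambda$. Altogether,
$$\limsup_{p\to\infty}\ \mathbb P\big(s_E\text{ has a pole in }[x,(\zeta_p(w')+E)/\lambda]\big)\lesssim1/x.\tag{8.2}$$

Now fix $t_1,\dots,t_l\in\mathbb R$ and put $E_j=\lambda t_j$. The functions $s_{E_j}$ map the upper half-plane to itself and are tight at $\omega=i$. They are therefore jointly tight for locally uniform convergence. By Lemma 7.2, their subsequential limits coincide. Hence their poles converge jointly to one and the same $\mathrm{Airy}_1$ process.

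By Corollary 5.3, with high probability, $n_+(H-E_j)-k_*$ is the number of poles of $s_{E_j}$ in $(t_j,(\zeta_p(w')+E_j)/\lambda)$. The Airy process almost surely has no point at a given location. Together with (8.2), this gives
$$\big(n_+(H-\lambda t_j)-k_*\big)_{j=1}^l\Longrightarrow\big(\#\{i:\chi_i>t_j\}\big)_{j=1}^l.$$
Since $\lambda^{-1}=\gamma p^{2/3}$, this is the assertion at a right edge. At a left edge we apply it to $-H$, which replaces $k_*$ by $p-k_*$ and $\gamma$ by $-\gamma$. ∎
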